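\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[left=2.55cm, right=2.55cm, bottom=3cm, top=3cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{definition}{Definition}[section]
\numberwithin{equation}{section}

\newcommand{\ddbar}{i\partial\bar\partial}
\newcommand{\ric}{\mathrm{Ric}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\hvol}{\widehat{\mathrm{vol}}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Local geometry of K\"ahler RCD spaces]{Ricci currents, normalized volumes and the local geometry of K\"ahler RCD spaces}
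\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the volume density of a singular K\"ahler metric with Ricci curvature bounded below is given at every point by a normalized volume, which is computed from the generic Lelong numbers of the Ricci current. Every holomorphic function has a well-defined order of vanishing on small geodesic balls. This order is a valuation, and all minimizing sequences for the normalized volume converge to it. On a projective variety, the sublevel sets of the density are algebraic. The results apply to the RCD spaces induced on log terminal varieties and to all non-collapsed limits of polarized K\"ahler manifolds with a lower Ricci bound.
\end{abstract}

\maketitle

\section{Introduction}

The recent papers \cite{GPSS, Sz, GS, FGS, GSS} have brought singular K\"ahler metrics into the theory of RCD spaces. Guo and Song \cite{GS} asked whether a singular K\"ahler metric with Ricci curvature bounded below induces a metric space homeomorphic to the underlying variety, and whether it satisfies the Sobolev inequality with the optimal exponent. They confirmed both under a condition on a resolution of singularities, which was later removed by Guo, Song and Sturm \cite{GSS}. The topology of these spaces is therefore understood. In this paper, we show that their local metric geometry is governed by an algebraic minimization problem attached to the Ricci current.

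Let $X$ be a connected compact normal K\"ahler space of dimension $n$, with regular part $X^\circ$ and a smooth K\"ahler metric $\theta_X$. The following definition collects the properties that we will use.

\begin{definition}\label{def}
Let $\omega$ be a closed positive $(1,1)$-current on $X$ with bounded local potentials, let $\mu=\omega^n/n!$, and let $d$ be a distance inducing the topology of $X$. We call $(X,\omega,d)$ a K\"ahler RCD space if the following hold.
\begin{enumerate}
\item $(X,d,\mu)$ is a non-collapsed ${\rm RCD}(-1,2n)$ space.
\item $\omega\geq c\theta_X$ for some $c>0$, and $\ric(\omega)\geq-\omega$ on $X^\circ$ as currents. That is, if $\omega=\ddbar\varphi$ in a chart of $X^\circ$, then $e^{-\varphi}\mu=e^{-\psi}dV$ with $\psi$ plurisubharmonic.
\item Local potentials $\varphi$ of $\omega$ and local holomorphic functions $f$ are locally Lipschitz for $d$, and they satisfy weakly
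$$\Delta\varphi=2n,\qquad \Delta\log(1+|f|^2)\geq0 .$$
\end{enumerate}
\end{definition}

Any other lower Ricci bound reduces to $-1$ by scaling. Proposition \ref{examples} gives two large families of examples. The first consists of the singular K\"ahler metrics whose completions are identified in \cite{Sz, GS, FGS, GSS}, including the K\"ahler-Einstein metrics on spaces with log terminal singularities. The second consists of all non-collapsed Gromov-Hausdorff limits of polarized K\"ahler manifolds with bounded diameter and Ricci curvature bounded below.

The basic local invariant of $(X,d)$ is the volume density
$$\Theta(x)=\lim_{r\to0}\frac{\mu(B_r(x))}{|B_r|}\in(0,1],$$
where $|B_r|=\pi^nr^{2n}/n!$ is the Euclidean volume. It is the volume ratio of every tangent cone at $x$, and $x$ is metrically regular exactly when $\Theta(x)=1$. One is led to the following questions.
\begin{enumerate}
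\item Can $\Theta(x)$ be computed from the singularities of $X$ and of $\ric(\omega)$ at $x$?
\item Do holomorphic functions have an order of vanishing with respect to $d$, and is it algebraically determined?
\item Does $\Theta$ decompose $X$ into algebraic pieces?
\end{enumerate}
The following answers are known.
\begin{enumerate}
\item For polarized K\"ahler-Einstein limits, Donaldson and Sun \cite{DS} constructed the valuation in Question (2). It minimizes the normalized volume of Li \cite{Li}, and the minimum is $n^n\Theta(x)$ \cite{HS, LX}. See \cite{Sz, Zh} for singular K\"ahler-Einstein metrics and \cite{dBS, Ka} for conical ones.
\item For polarized limits with only a lower Ricci bound, Liu and Sz\'ekelyhidi \cite{LS1} showed that $\{\Theta<1\}$ is a countable union of subvarieties, and characterized it in $X^\circ$ by the Lelong numbers of the Ricci current. They also showed that tangent cones are affine varieties \cite{LS2}.
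\end{enumerate}
The theory of \cite{DS} uses the Einstein equation to prove that the degrees of homogeneous holomorphic functions are the same on all tangent cones at a point. This argument is not available under a lower Ricci bound, where the Ricci potential is an essentially arbitrary plurisubharmonic function. We will answer all three questions in this generality.

A divisor over $x$ is a prime divisor $E$ on a smooth proper modification $\pi:Y\to X$ with $\pi(E)=\{x\}$. Locally on $Y$, one can write $\pi^*(e^{-\varphi}\mu)=|J|^2e^{-\psi}dV$ with $J$ holomorphic and $\psi$ plurisubharmonic (Lemma \ref{structure}). We define the log discrepancy of $E$ with respect to $\omega$ by
$$A_\omega(E)=1+\ord_EJ-\ord_E\psi .$$
Here $\ord_E\psi$ is the generic Lelong number, normalized by $\ord_E\log|f|^2=\ord_Ef$. If $X$ has log terminal singularities, $A_\omega(E)$ is the usual log discrepancy $A_X(E)$ minus the generic Lelong number of the Ricci potential along $E$. For a valuation $w$ of $\cO_x=\cO_{X,x}$ centered at $x$, put
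$$\fa_t(w)=\{f\in\cO_x: w(f)\geq t\},\qquad \vol(w)=\lim_{t\to\infty}\frac{n!}{t^n}\dim\cO_x/\fa_t(w).$$
The normalized volume of $\omega$ at $x$ is
\begin{equation}\label{hvol}
\hvol(x,\omega)=\inf_E A_\omega(E)^n\vol(\ord_E),
\end{equation}
where $E$ runs over the divisors over $x$. Our first main result is the following formula.

\begin{theorem}\label{main1}
Let $(X,\omega,d)$ be a K\"ahler RCD space of dimension $n$. Then for every $x\in X$,
$$\Theta(x)=\frac{\hvol(x,\omega)}{n^n}.$$
\end{theorem}

In particular, the density depends only on the singularity type of the volume form $\omega^n$. Our next result shows that the same is true for the growth of holomorphic functions. We normalize each divisor over $x$ by setting $w_E=n\ord_E/A_\omega(E)$, so that Theorem \ref{main1} reads $\Theta(x)=\inf_E\vol(w_E)$.

\begin{theorem}\label{main2}
Let $(X,\omega,d)$ be a K\"ahler RCD space and $x\in X$. Then the following hold.
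\begin{enumerate}
\item For every nonzero $f\in\cO_x$, the limit
$$v(f)=\lim_{r\to0}\frac{\log\sup_{B_r(x)}|f|}{\log r}$$
exists and is finite.
\item $v$ is a valuation centered at $x$, and $\vol(v)=\Theta(x)$.
\item There exists $C>0$ such that for every divisor $E$ over $x$ and every nonzero $f\in\cO_x$,
\begin{equation}\label{stab}
|w_E(f)-v(f)|\leq C\big(\vol(w_E)-\Theta(x)\big)^{\frac1{n+2}}\max\{w_E(f),v(f)\}.
\end{equation}
In particular, $w_{E_j}\to v$ for every minimizing sequence $E_j$ in \eqref{hvol}.
\end{enumerate}
\end{theorem}

The third result is an analogue for the volume density of Siu's analyticity theorem for Lelong numbers.

\begin{theorem}\label{main3}
Let $(X,\omega,d)$ be a K\"ahler RCD space with $X$ projective. Then $\{x\in X:\Theta(x)\leq t\}$ is Zariski closed for every $t\in\mathbb{R}$.
\end{theorem}

We record some consequences. The last one gives the optimal constant in the Sobolev inequality asked for in \cite{GS}.

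\begin{corollary}\label{cor}
Let $(X,\omega,d)$ be a K\"ahler RCD space.
\begin{enumerate}
\item Suppose $(X,D)$ is a projective klt pair and $\omega^n$ is comparable to an adapted measure of $(X,D)$. Then $n^n\Theta(x)$ is the normalized volume of $x\in(X,D)$, and $v$ is its minimizer. Hence $v$ is quasi-monomial with finitely generated graded ring.
\item Suppose $x\in X^\circ$, and let $\ell$ and $c\in(1,\infty]$ be the Lelong number and the integrability exponent of the Ricci potential $\psi$ at $x$, normalized to be $1$ and $n$ for $\log|z|^2$. Then
$$(1-1/c)^n\leq\Theta(x)\leq(1-\ell/n)^n .$$
\item Let $n\geq2$. The infimum of the constants $S$ for which
$$\|u\|^2_{L^{2n/(n-1)}}\leq S\|\nabla u\|^2_{L^2}+S'\|u\|_{L^2}^2$$
holds on $X$ for some $S'$ is $nS_0\big(\min_x\hvol(x,\omega)\big)^{-1/n}$. Here $S_0$ is the best constant on $\mathbb{R}^{2n}$.
\end{enumerate}
\end{corollary}

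The proofs of Theorems \ref{main1} and \ref{main2} use no complex structure on tangent cones. For the upper bound on $\Theta$, we estimate the entropy of a peak function from both sides. One side is the logarithmic Sobolev inequality, as in Carlen's proof of the Wehrl entropy bound \cite{Ca}. The other is Berndtsson's convexity \cite{Bn, BnL} along a ray of envelopes as in \cite{RW}. Related global arguments appear in \cite{Be2, DSz}. For the lower bound, we adapt the determinant method of Colding and Minicozzi \cite{CM}, using a metric version of Berman's local Morse inequality \cite{Be1}. We then extract an ideal from a divergent family of norms, in the spirit of \cite{BBJ}. Theorem \ref{main2} comes from a midpoint argument, which parallels the algebraic uniqueness proofs in \cite{XZ1, BLQ}.

Finally, we remark that no claim is made about the uniqueness of metric tangent cones. We also do not know whether $v$ is quasi-monomial for a general Ricci current.

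\section{K\"ahler RCD spaces}

In this section, we collect the facts we need about RCD spaces and verify Definition \ref{def} in the main examples. The metric of $\ddbar|z|^2$ is normalized by $d(0,z)^2=2|z|^2$, so that $\mu$ is the Riemannian volume. We write $d_y=d(y,\cdot)$. The following hold on a non-collapsed ${\rm RCD}(-\delta,2n)$ space with $\delta\leq1$.

\begin{enumerate}
\item[(R1)] The Bishop and Bishop-Gromov inequalities hold, and $\Theta=1$ almost everywhere. Volumes of balls are continuous under non-collapsed Gromov-Hausdorff convergence \cite{DG}. If the space is compact, $C^{-1}r^{2n}\leq\mu(B_r(y))\leq Cr^{2n}$ for $r\leq1$.
\item[(R2)] $\Delta(d_y^2/2)\leq2n+\delta d_y^2$ \cite{Gi}.
\item[(R3)] If $u\geq0$ and $\Delta u\geq-4nr^{-2}u$ on $B_r(y)$ with $r\leq1$, then
$$\sup_{B_{r/2}(y)}u\leq\frac{C(n)}{\mu(B_r(y))}\int_{B_r(y)}u\,d\mu .$$
This is Moser's estimate, which follows from volume doubling and the Poincar\'e inequality. It applies to $u=|f|^2$ for holomorphic $f$ on a K\"ahler RCD space.
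\item[(R4)] For every $\vartheta<\Theta(x)$, there is a ball centered at $x$ such that every Lipschitz function $u$ compactly supported in it with $\int u^2d\mu=1$ satisfies
$$\int u^2\log u^2\,d\mu\leq n\log\Big(\frac1{\pi en}\int|\nabla u|^2d\mu\Big)-\log\vartheta .$$
\end{enumerate}
For (R4), recall from \cite[Section 3]{NV} that subsets of a sufficiently small ball satisfy the isoperimetric inequality of $(\mathbb{R}^{2n},\vartheta\,dx)$, and hence the corresponding P\'olya-Szeg\H{o} inequality. Symmetrization reduces (R4) to the Euclidean logarithmic Sobolev inequality.

\begin{prop}\label{examples}
The following are K\"ahler RCD spaces.
\begin{enumerate}
\item A current $\omega$ on $X$ with bounded local potentials and $\ric(\omega)\geq-\omega$ on $X^\circ$, which is a $C^2$ K\"ahler metric on a dense Zariski open set $X'\subset X^\circ$, provided that the completion of $(X',\omega)$ is a non-collapsed ${\rm RCD}(-1,2n)$ space and the identity of $X'$ extends to a homeomorphism from it to $X$.
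\item A Gromov-Hausdorff limit of polarized K\"ahler manifolds $(M_j,L_j,\omega_j)$ of dimension $n$ with $\ric(\omega_j)\geq-\omega_j$, bounded diameter, and volume bounded away from $0$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) Since the potentials are bounded, $X\setminus X'$ has zero capacity (c.f. \cite{So} and \cite[Section 3]{GS}). The functions $\varphi$, $f$ and $\log(1+|f|^2)$ are locally bounded. On $X'$ they satisfy the relations in Definition \ref{def}(3), together with $\Delta f=0$. By the usual cut-off argument, they lie in $W^{1,2}_{loc}$ and satisfy these relations across $X\setminus X'$. The gradient estimate of \cite{Ji} shows that $\varphi$ and $f$ are locally Lipschitz. Applied to the coordinates of local embeddings, this gives $\omega\geq c\theta_X$.

(2) By \cite[Theorem 1.1]{LS1} and the partial $C^0$-estimate in its proof, there is a fixed $k$ such that, along a subsequence, $L_j^k$ gives uniformly Lipschitz embeddings $M_j\subset\mathbb{P}^{N_0}$. The images converge as varieties to a normal variety $X$, and the embeddings converge to a homeomorphism from the metric limit onto $X$. Moreover $\omega_j=k^{-1}\omega_{FS}+\ddbar u_j$, where the $u_j$ are uniformly bounded and uniformly Lipschitz. Let $u$ be a subsequential limit and $\omega=k^{-1}\omega_{FS}+\ddbar u$. Then $\omega\geq c\,\omega_{FS}$.

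Near points of $X^\circ$, the submanifolds $M_j$ converge smoothly, so $\omega_j^n\to\omega^n$ weakly there. The total masses agree, so $\omega^n/n!$ is the limit measure. This gives Definition \ref{def}(1). Local holomorphic functions on $X$ are restrictions of ambient ones. Hence Definition \ref{def}(3) passes to the limit from $M_j$, by the stability of Sobolev functions \cite{AH}. In charts, $e^{-\varphi_j}\omega_j^n/n!=e^{-\psi_j}dV$, where the $\psi_j$ are plurisubharmonic and uniformly bounded above, and $\int e^{-\psi_j}dV\leq C$. A subsequence converges in $L^1_{loc}$ to some $\psi$, and $e^{-\psi}$ is integrable by Fatou's lemma. By openness \cite{GZ2} and semicontinuity \cite{DK}, $e^{-\psi_j}\to e^{-\psi}$ in $L^1_{loc}$. This gives Definition \ref{def}(2).
\end{proof}

\section{The Ricci current and log discrepancies}

From now on, $(X,\omega,d)$ is a K\"ahler RCD space and $x\in X$ is fixed. We write $B_r=B_r(x)$ inside $X$, and
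$$\Theta=\Theta(x),\qquad \hat\Theta=n^{-n}\hvol(x,\omega).$$
Let $z=(z_1,\dots,z_{N_0})$ be a local embedding with $z(x)=0$, such that $z'=(z_1,\dots,z_n)$ is a finite map near $x$. Let $\omega=\ddbar\varphi$ near $x$. We fix a connected Stein neighborhood $U$ of $x$, relatively compact in the domain of these data. Then $|z|\leq Cd_x$ on $U$.

Let $\fm\subset\cO_x$ be the maximal ideal. For an $\fm$-primary ideal $\fa$, we write $\mult(\fa)$ for its Samuel multiplicity and $|\fa|^2$ for the sum of the squared moduli of a set of generators. By \cite{Cu},
\begin{equation}\label{volmult}
\vol(\ord_E)=\lim_{t\to\infty}\frac{\mult(\fa_t(\ord_E))}{t^n}=\inf_{\fa}\frac{\mult(\fa)}{(\ord_E\fa)^n}.
\end{equation}

\begin{lemma}\label{structure}
Let $\pi:Y\to X$ be a smooth proper modification. Near each point of $Y$, there exist a holomorphic function $J\not\equiv0$, a plurisubharmonic function $\psi$ and $\delta>0$ such that
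$$\pi^*(e^{-\varphi}\mu)=|J|^2e^{-\psi}dV,\qquad |J|^2e^{-(1+\delta)\psi}\in L^1 .$$
Every divisor $E$ over this neighborhood satisfies
\begin{equation}\label{Aform}
A_\omega(E)=A_Y(E)+\ord_EJ-\ord_E\psi>\delta\ord_E\psi\geq0 .
\end{equation}
\end{lemma}

\begin{proof}
Let $J$ be the product of a nonzero $n\times n$ Jacobian minor of $\pi$ and a nonzero function vanishing on $\pi^{-1}(X\setminus X^\circ)$. Since $\omega\geq c\theta_X$, we have $\pi^*\mu\geq c|J|^2dV$. So the function $\psi$ defined by the displayed identity is plurisubharmonic off $\{J=0\}$ and bounded above, and it extends across $\{J=0\}$. The measure $\mu$ is finite, so $\delta$ exists by strong openness \cite{GZ2}. Integrability near a general point of $E$ gives $A_Y(E)+\ord_EJ>(1+\delta)\ord_E\psi$, which is \eqref{Aform}.
\end{proof}

Let $E$ be a divisor over $x$. Choose coordinates $(y_1,\dots,y_n)$ near a general point of $E$, with $E=\{y_1=0\}$, such that the closed unit polydisc lies in the chart and is mapped into $U$. For $t\geq0$, we define the tube
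$$S_t=\pi\{|y_1|^2<e^{-t},\ |y_2|<1,\dots,|y_n|<1\}.$$

\begin{lemma}\label{tube}
There exists $c>0$ such that for all $F\in\cO(U)$ and $t\geq0$,
$$\int_{S_t}|F|^2d\mu\geq c\,e^{-A_\omega(E)t}|F(x)|^2 .$$
If $F$ is bounded, then $|F|^2\leq e^{-t\ord_EF}\sup_U|F|^2$ on $S_t$.
\end{lemma}

\begin{proof}
On the polydisc, $\psi\leq(\ord_E\psi)\log|y_1|^2+C$, so that $\pi^*\mu\geq c|y_1|^{2A_\omega(E)-2}dV$. Since $F\circ\pi=F(x)$ on $E$, the first estimate is the sub-mean value inequality in $y_1$. The second is the Schwarz lemma.
\end{proof}

\begin{lemma}\label{valuative}
Let $\fb\supset\fm^M$ be an ideal and $p>0$. If $|\fb|^{-2p}$ is not $\mu$-integrable on any neighborhood of $x$, then $n^n\hat\Theta\leq p^n\mult(\fb)$.
\end{lemma}

\begin{proof}
Clearly $\fb\subset\fm$. On a resolution, $|J|^2e^{-\psi}|\fb|^{-2p}$ fails to be integrable near some point $y$ over $x$. By the valuative criterion of integrability \cite[Theorem 5.5]{BFJ}, for every $\epsilon>0$ there is a divisor $E$ centered at $y$ with
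$$A_Y(E)+\ord_EJ\leq(1+\epsilon)(\ord_E\psi+p\ord_E\fb).$$
By \eqref{Aform}, $(1-\epsilon/\delta)A_\omega(E)\leq(1+\epsilon)p\ord_E\fb$. We apply \eqref{volmult} and let $\epsilon\to0$.
\end{proof}

\begin{lemma}\label{remez}
The following hold.
\begin{enumerate}
\item For every $f\not\equiv0$ holomorphic near $\overline U$, there exist $C,\gamma>0$ such that $\mu(U\cap\{|f|<t\})\leq Ct^\gamma$ for all $t>0$.
\item There exists $C_1\geq1$ with the following property. For each $q\geq1$ there is $c_q>0$ such that
$$\int_S|p(z')|^2d\mu\geq c_q\,\mu(S)^{C_1q}\|p\|^2$$
for all Borel sets $S\subset U$ and all polynomials $p$ of degree at most $q$. Here $\|p\|$ is the norm of the coefficient vector.
\end{enumerate}
\end{lemma}

\begin{proof}
On a resolution, $\mu$ has an $L^{1+\delta}$ density by Lemma \ref{structure}. Small negative powers of a nonzero holomorphic function are integrable, so (1) follows from H\"older's inequality. The same argument, applied to the Jacobian of $z'\circ\pi$, gives $\mu(S)\leq C\,{\rm Leb}(z'(S))^{\gamma}$ for some $\gamma>0$. By the Remez inequality \cite{BG}, we get $\mu(U\cap\{|p|\leq t\|p\|\})\leq C_qt^{\gamma/q}$. Choosing $t$ so that the right side is $\mu(S)/2$ proves (2).
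\end{proof}

\section{Convexity of Bergman kernels}

For a bounded measurable function $\Phi$ on $U$, we let
$$K(\Phi)=\sup\Big\{|F(x)|^2:\ F\in\cO(U),\ \int_U|F|^2e^{-\Phi-\varphi}d\mu\leq1\Big\}.$$
By (R3), the supremum is finite and attained. The following is Berndtsson's theorem \cite{Bn} in our setting, with the proof of \cite{GZ1}. It is here that the positivity of the Ricci current enters.

\begin{lemma}\label{convex}
Let $t\mapsto\Phi_t$, $t\in\mathbb{R}$, be a family of bounded functions on $U$ which is continuous in the sup norm. If $\Phi_{{\rm Re}\,\tau}(y)$ is plurisubharmonic on $(U\cap X^\circ)\times\mathbb{C}$, then $\log K(\Phi_t)$ is convex in $t$.
\end{lemma}

\begin{proof}
Choose $h\in\cO(U)$, $h\not\equiv0$, such that $U'=U\setminus\{h=0\}$ is smooth and $\Omega=dz_1\wedge\dots\wedge dz_n$ has no zeros on $U'$. Then $U'$ is a Stein manifold, and $e^{-\varphi}\mu=e^{-\psi}i^{n^2}\Omega\wedge\overline\Omega$ on $U'$ with $\psi$ plurisubharmonic.

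Let $D$ be a disc centered at $\tau_0$, and let $F$ be extremal for $K(\Phi_{{\rm Re}\,\tau_0})$. By the optimal extension theorem \cite{GZ1}, $F$ extends to a holomorphic function $F_\tau(y)$ on $U'\times D$ such that the average over $D$ of
$$\|F_\tau\|^2=\int_{U'}|F_\tau|^2e^{-\Phi_{{\rm Re}\,\tau}-\varphi}d\mu$$
is at most $1$. Since $\omega\geq c\theta_X$, this function extends across $\{h=0\}$ in $X^\circ$, and then to $U\times D$ by normality. We average the inequality $\log|F_\tau(x)|^2\leq\log K(\Phi_{{\rm Re}\,\tau})+\log\|F_\tau\|^2$ over $D$. By the subharmonicity of the left side and Jensen's inequality, the continuous function $\log K(\Phi_{{\rm Re}\,\tau})$ is subharmonic. Hence it is convex in ${\rm Re}\,\tau$.
\end{proof}

\section{Proof of Theorem \ref{main1}: the upper bound}

In this section, we will prove $\Theta\leq\hat\Theta$. By \eqref{volmult}, it suffices to establish the following.

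\begin{prop}\label{upper}
Let $\fa$ be an $\fm$-primary ideal, $E$ a divisor over $x$, and $\alpha=A_\omega(E)/\ord_E\fa$. Then $n^n\Theta\leq\alpha^n\mult(\fa)$.
\end{prop}

Fix $\vartheta<\Theta$ and a ball $B_{2r_0}\Subset U$ on which (R4) holds. Let $g=\log|\fa|^2$. Choose a smooth cut-off function $\chi$, equal to $1$ near $x$, whose support lies in $B_{r_0}$ and is so small that $g$ is negative on it with $x$ as its only pole. Since $\omega\geq c\theta_X$, there exists $\bar s>0$ such that $s\chi g$ is $\omega$-plurisubharmonic for $0\leq s\leq\bar s$.

\begin{lemma}\label{envelope}
For $0\leq s\leq\bar s$, there is an $\omega$-plurisubharmonic function $u_s$ on $X^\circ$ with $s\chi g\leq u_s\leq0$ such that
\begin{enumerate}
\item $u_s+st\leq C$ on $S_{t/\ord_E\fa}$ for all $t\geq0$,
\item $\mu\{u_s<0\}\leq(2\pi s)^n\mult(\fa)/n!$.
\end{enumerate}
\end{lemma}

\begin{proof}
We work on a K\"ahler resolution on which $\fa$ becomes the ideal of a divisor $D$. Let $u_s$ be the upper semicontinuous envelope of all $\omega$-plurisubharmonic functions $u\leq0$ with $u\leq s\chi g+O(1)$.

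For any such $u$, the function $u+\varphi-s(\ord_E\fa)\log|y_1|^2$ is plurisubharmonic on the polydisc of Lemma \ref{tube}. The maximum principle in $y_1$ bounds it by $\sup_U\varphi$, which gives (1).

The current $\omega+s\ddbar(\chi g)$ is the sum of $2\pi s[D]$ and a positive current with bounded potentials. Since $\mult(\fa)=-(-D)^n$ and $D$ is contracted to $x$, its non-pluripolar mass is $\int_X\omega^n-(2\pi s)^n\mult(\fa)$. By monotonicity \cite{WN}, the mass of $\omega+\ddbar u_s$ is at least as large. On the other hand, \cite[Theorem 3.8]{DDL} gives
$$\langle(\omega+\ddbar u_s)^n\rangle\leq{\bf 1}_{\{u_s=0\}}\omega^n .$$
This proves (2).
\end{proof}

For a large integer $k$, let $s_j=j\bar s/k^2$ for $0\leq j\leq k^2$, and define on $U\cap X^\circ$
$$\phi_t=\max_j\,(u_{s_j}+s_jt),\qquad G=\max\{s_j:u_{s_j}=0\}.$$
Since $u_0=0$, we have $\phi_0=0$ and $tG\leq\phi_t\leq\bar st$ for $t\geq0$. Also $G=\bar s$ outside $B_{r_0}$. By Lemma \ref{envelope}(2), for $s\leq\bar s$,
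$$\mu\{G<s\}\leq(2\pi)^n(s+\bar s/k^2)^n\mult(\fa)/n! .$$
Therefore, for fixed $\beta>0$ and $k\to\infty$,
\begin{equation}\label{partition}
\int_Ue^{-\beta kG}d\mu\leq(1+o(1))\Big(\frac{2\pi}{\beta k}\Big)^n\mult(\fa).
\end{equation}

Let $F$ be extremal for $K(k\varphi)$. Then $\rho=|F|^2e^{-(k+1)\varphi}$ is a probability density on $U$.

\begin{lemma}\label{moment}
$k\int_UG\rho\,d\mu\leq\alpha$.
\end{lemma}

\begin{proof}
The weights $\Phi_t=k(\varphi+\phi_t)$ satisfy the assumptions of Lemma \ref{convex}. By Lemma \ref{envelope}(1) and Lemma \ref{tube}, $K(\Phi_t)\leq C_ke^{\alpha t}$ for $t\geq0$. Convexity improves this to $K(\Phi_t)\leq K(\Phi_0)e^{\alpha t}$. Using $F$ as a competitor for $K(\Phi_t)$, we obtain
$$\int_Ue^{-tkG}\rho\,d\mu\geq\int_Ue^{-k\phi_t}\rho\,d\mu\geq\frac{K(\Phi_0)}{K(\Phi_t)}\geq e^{-\alpha t}.$$
The lemma follows by differentiating at $t=0$.
\end{proof}

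\begin{proof}[Proof of Proposition \ref{upper}]
By Lemma \ref{moment}, $\int_{U\setminus B_{r_0}}\rho\,d\mu=O(1/k)$. Let $\eta$ be a fixed Lipschitz cut-off function, equal to $1$ on $B_{r_0}$ and compactly supported in $B_{2r_0}$. Then $a_k=\int\eta^2\rho\,d\mu\to1$.

Let $h=(|F|^2+\epsilon)^{1/2}e^{-(k+1)\varphi/2}$. By Definition \ref{def}(3), $\Delta\log h\geq-n(k+1)$. Testing against $\eta^2h^2$ gives
$$2\int\eta^2|\nabla h|^2d\mu+2\int\eta h\langle\nabla\eta,\nabla h\rangle d\mu\leq n(k+1)\int\eta^2h^2d\mu .$$
For $\epsilon$ small, $\int|\nabla\eta|^2h^2d\mu$ is bounded independently of $k$. Hence
$$\int|\nabla(\eta h)|^2d\mu\leq\frac{nk}2+O(\sqrt k).$$
We apply (R4) to the normalization of $\eta h$ and let $\epsilon\to0$. The probability density $\tilde\rho=\eta^2\rho/a_k$ then satisfies
$$-\int\tilde\rho\log\tilde\rho\,d\mu\geq n\log\frac{2\pi e}k+\log\vartheta+o(1).$$
On the other hand, Jensen's inequality, Lemma \ref{moment} and \eqref{partition} give
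\begin{align*}
-\int\tilde\rho\log\tilde\rho\,d\mu&\leq\beta k\int G\tilde\rho\,d\mu+\log\int_Ue^{-\beta kG}d\mu\\
&\leq\beta\alpha+n\log\frac{2\pi}{\beta k}+\log\mult(\fa)+o(1).
\end{align*}
Choosing $\beta=n/\alpha$ and letting $k\to\infty$, we get $\vartheta\leq\alpha^n\mult(\fa)/n^n$. Now let $\vartheta\to\Theta$.
\end{proof}

\section{Uniform estimates for holomorphic functions}

For a bounded holomorphic function $f$ on $U$ and $m>0$, let
$$Q_m(f)=\int_U|f|^2e^{-md_x^2/2}d\mu .$$
The main result of this section bounds from below the rate at which $Q_m$ decays on an arbitrary finite-dimensional space. Determinants are taken in any fixed basis.

\begin{prop}\label{det}
For every $\epsilon>0$ there exists $R_0>0$ with the following property. For each $R>0$ there is $m_0$ such that, for all $m\geq m_0$ and all finite-dimensional spaces $V$ of bounded holomorphic functions on $U$,
$$-m\frac d{dm}\log\det(Q_m|_V)\geq R\dim V-(\Theta+\epsilon)\frac{(R+R_0)^{n+1}}{(n+1)!}.$$
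\end{prop}

We begin with an almost sharp mean value inequality. It involves only the Laplacian of the weight, which is why the distance function can be used in place of a K\"ahler potential.

\begin{lemma}\label{mean}
For every $\epsilon\in(0,1)$ there exist $L>1$ and $\delta>0$ such that the following holds. Let $y$ be a point of a non-collapsed ${\rm RCD}(-\delta,2n)$ space with $\mu(B_{2L}(y))\geq(1-\delta)|B_{2L}|$. If $\rho>0$ is Lipschitz and $\Delta\log\rho\geq-2n-\delta$ on $B_{2L}(y)$, then
$$\rho(y)\leq\frac{1+\epsilon}{(2\pi)^n}\int_{B_{2L}(y)}\rho\,d\mu .$$
\end{lemma}

\begin{proof}
Let $\gamma(r)=c_L(2\pi)^{-n}e^{-r^2/2}{\bf 1}_{\{r<L\}}$ be the truncated Gaussian probability density on $\mathbb{R}^{2n}$. We fix $L$ with $c_L\leq1+\epsilon/4$, and write $o(1)$ for errors that tend to $0$ with $\delta$. By (R1), $\mu(B_r(y))=(1+o(1))|B_r|$ uniformly for $r\leq L$. So the integrals of the radial functions below differ from the Euclidean ones by a factor $1+o(1)$.

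Normalize $\int_{B_{2L}(y)}\rho\,d\mu=1$, and let $u=\log(\rho+\epsilon/(4|B_L|))$. Then $\Delta u\geq-2n-\delta$. By (R3), $|u|\leq M_0$ on $B_L(y)$ for a constant $M_0=M_0(n,L,\epsilon)$.

For small $\tau>0$, let $\gamma_\tau={\bf 1}_{\{r<\tau\}}/|B_\tau|$. Let $\zeta$ be the radial solution of $\Delta\zeta=\gamma-\gamma_\tau$ on $\mathbb{R}^{2n}$ that vanishes for $r\geq L$. It satisfies
$$\zeta\geq0,\qquad -Cr^{1-2n}\leq\zeta'\leq0,\qquad 2n\int_{\mathbb{R}^{2n}}\zeta\,dx\leq\int_{\mathbb{R}^{2n}}\frac{r^2}2\gamma\,dx .$$
We now regard these as functions of $r=d_y$. By (R2), $\Delta\zeta\geq\gamma-\gamma_\tau-\delta r|\zeta'|$. Since $M_0-u\geq0$, integration by parts gives
$$\int(M_0-u)(\gamma-\gamma_\tau)\,d\mu\leq(2n+\delta)\int\zeta\,d\mu+o(1)\leq\int\frac{r^2}2\gamma\,d\mu+o(1),$$
uniformly in $\tau$. Letting $\tau\to0$ and applying Jensen's inequality, we obtain
$$u(y)\leq\int\Big(u+\frac{r^2}2\Big)\gamma\,d\mu+o(1)\leq\log\Big(\frac{c_L}{(2\pi)^n}\int_{B_L(y)}e^ud\mu\Big)+o(1).$$
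Thus $\rho(y)\leq(2\pi)^{-n}(1+\epsilon/4)^2(1+o(1))$, which proves the lemma.
\end{proof}

\begin{lemma}\label{regular}
For all $\delta,\epsilon>0$ there exists $\eta>0$ such that the following holds for $r\leq\eta$. Outside a set of measure at most $\epsilon r^{2n}$, every $y\in B_r$ satisfies $\mu(B_s(y))\geq(1-\delta)|B_s|$ for all $s\leq\eta r$.
\end{lemma}

\begin{proof}
Suppose this fails for $\eta_j\to0$ and $r_j\leq\eta_j$. We may assume that $(X,d/r_j,x)$ converges to a tangent cone $Z$. The open sets
$$Z_s=\{y\in Z:\mu_Z(B_s(y))>(1-\delta/2)|B_s|\}$$
increase to a set of full measure as $s\to0$. So some $Z_s$ contains a compact subset $Z'$ of the unit ball that misses less than $\epsilon/2$ of its measure. By volume convergence and Bishop-Gromov, for large $j$ all points close to $Z'$ satisfy the required inequality at all scales below $s$. These points miss less than $\epsilon$ of the measure of the rescaled ball, which is a contradiction.
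\end{proof}

\begin{proof}[Proof of Proposition \ref{det}]
Let $f_i$ be a $Q_m$-orthonormal basis of $V$, and $b=\sum_i|f_i|^2e^{-md_x^2/2}$. Then $\int_Ub\,d\mu=\dim V$, and
\begin{equation}\label{layer}
\begin{split}
-m\frac d{dm}\log\det(Q_m|_V)&=\int_U\frac{md_x^2}2\,b\,d\mu\\
&\geq\int_0^R\Big(\dim V-\int_{\{md_x^2<2t\}}b\,d\mu\Big)dt .
\end{split}
\end{equation}
Note that $b(y)$ is the supremum of $|f(y)|^2e^{-md_x^2(y)/2}$ over $f\in V$ with $Q_m(f)=1$. By (R2),
$$\Delta\log\big((|f|^2+\epsilon')e^{-md_x^2/2}\big)\geq-m(2n+d_x^2)$$
for all $\epsilon'>0$. After rescaling the metric by $\sqrt m$ and letting $\epsilon'\to0$, (R3) shows that $b\leq Cm^n$ near $x$, with $C$ independent of $V$ and $m\geq m_0$.

Given $\epsilon_1>0$, take $L,\delta$ from Lemma \ref{mean}, and then take $\eta$ from Lemma \ref{regular} for $\delta$ and $\epsilon_1$. Set $R_0=2L^2/\eta^2$. For $R_0\leq t\leq R+R_0$ and $r=\sqrt{2t/m}$, we have $2L/\sqrt m\leq\eta r$. Thus for large $m$, Lemma \ref{mean} gives $b\leq(1+\epsilon_1)(m/2\pi)^n$ on $B_r$ outside a set of measure $\epsilon_1r^{2n}$. Therefore
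$$\int_{B_r}b\,d\mu\leq(1+\epsilon_1)\Big(\frac m{2\pi}\Big)^n\mu(B_r)+C\epsilon_1m^nr^{2n}\leq(\Theta+\epsilon)\frac{t^n}{n!},$$
if $\epsilon_1$ is small and $m$ is large. Consequently the inner integral in \eqref{layer} is at most $(\Theta+\epsilon)(t+R_0)^n/n!$ for all $t\leq R$. This completes the proof.
\end{proof}

\section{Proof of Theorem \ref{main1}: the lower bound}

In this section, we will prove $\hat\Theta\leq\Theta$. Fix an integer $\kappa\geq1$. For a large integer $\Lambda$, let $M=\kappa\Lambda$, and let $P$ be the space of restrictions to $U$ of polynomials in $z$ of degree at most $M$. We fix a positive definite Hermitian form $H_*$ on $P$. For another such form $H$, with orthonormal basis $f_i$, and for $T\in\mathbb{R}$, we define
$$\Phi_{H,T}=\log\Big(1+\sum_i|f_i|^2+e^{\Lambda T}|z|^{2M}\Big).$$

\begin{definition}\label{adm}
A family $H_T$, indexed by a sequence $T\to\infty$, is admissible if
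\begin{enumerate}
\item $C^{-1}e^{-\Lambda T}H_*\leq H_T\leq CH_*$ for some $C$,
\item for each $p>0$ there is $C_p$ such that $\log K(p\Phi_{H_T,T})\leq nT+C_p$.
\end{enumerate}
\end{definition}

Write the eigenvalues of $H_T$ relative to $H_*$ as $e^{-\lambda_i(T)T}$, with an $H_*$-orthonormal eigenbasis $e_i(T)$. We always pass to a subsequence along which $\lambda_i(T)\to\lambda_i\in[0,\Lambda]$ and $e_i(T)\to e_i$. The counting function of the family is
$$N(\sigma)=\#\{i:\lambda_i<\sigma\}.$$

\begin{prop}\label{count}
For every $\epsilon>0$ there exists $\Lambda_0=\Lambda_0(\epsilon,\kappa)$ such that, if $\Lambda\geq\Lambda_0$, every admissible family satisfies
$$N(\sigma)\geq\hat\Theta\,\frac{\sigma^n}{n!}-\epsilon\Lambda^n,\qquad 0<\sigma\leq\Lambda .$$
\end{prop}

\begin{proof}
We join $H_*$ to $H_T$ by the weights
$$\Psi_{T,t}=\log\Big(1+\sum_ie^{\lambda_i(T)t}|e_i(T)|^2+e^{\Lambda t}|z|^{2M}\Big).$$
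Then $\Psi_{T,0}=\Phi_{H_*,0}$ and $\Psi_{T,T}=\Phi_{H_T,T}$. By Lemma \ref{convex}, $\log K(p\Psi_{T,t})\leq nt+C_p'$ for $0\leq t\leq T$. Taking $F=1$ as a competitor gives $\int_Ue^{-p\Psi_{T,t}}d\mu\geq ce^{-nt}$. We let $T\to\infty$ with $t$ fixed, and obtain for all $t\geq0$
$$\int_U\Big(1+\sum_ie^{\lambda_it}|e_i|^2+e^{\Lambda t}|z|^{2M}\Big)^{-p}d\mu\geq ce^{-nt}.$$

Let $\fb\subset\cO_x$ be the ideal generated by $\fm^M$ and the $e_i$ with $\lambda_i\geq\sigma$. The last inequality gives $\int_U|\fb|^{-2p}d\mu\geq ce^{(p\sigma-n)t}$, so this integral is infinite when $p\sigma>n$. Since $|\fb|$ is bounded below away from $x$, Lemma \ref{valuative} gives
$$\mult(\fb)\geq\hat\Theta\sigma^n .$$
On the other hand, $\dim\cO_x/\fb\leq N(\sigma)$, because $P$ maps onto $\cO_x/\fm^M$.

We compare these two quantities by the asymptotic Lech inequality of Blum and Liu \cite[Lemma 13]{BL}. It states that for $\delta\in(0,1)$ and $M$ sufficiently large, every ideal with $\fm^M\subset\fb'\subset\fm^{\lceil\delta M\rceil}$ satisfies $\mult(\fb')\leq(1+\delta)\,n!\dim\cO_x/\fb'$. Taking $\fb'=\fb\cap\fm^{\lceil\delta M\rceil}$, we get
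$$\hat\Theta\sigma^n\leq\mult(\fb')\leq(1+\delta)\,n!\,\big(N(\sigma)+C\lceil\delta\kappa\Lambda\rceil^n\big).$$
The proposition follows by choosing $\delta$ small in terms of $\epsilon$ and $\kappa$.
\end{proof}

We apply this to the norms defined by geodesic balls. For $r=e^{-T/2}$, let
$$H^0_T(f)=e^{nT}\int_{B_r}|f|^2d\mu+e^{-\Lambda T}H_*(f).$$

\begin{lemma}\label{balls}
Along any sequence $T\to\infty$, the family $H^0_T$ is admissible. For every $\epsilon>0$, if $\Lambda$ is sufficiently large, its counting function satisfies
$$\int_0^\Lambda N^0(\sigma)\,d\sigma\leq\Theta\frac{\Lambda^{n+1}}{(n+1)!}+\epsilon\Lambda^{n+1}.$$
\end{lemma}

\begin{proof}
Condition (1) of Definition \ref{adm} is clear. By (R3) and $|z|\leq Cd_x$, the weight $\Phi_{H^0_T,T}$ is bounded on $B_{r/2}$ uniformly in $T$. Also $|F(x)|^2\leq Ce^{nT}\int_{B_{r/2}}|F|^2d\mu$ for all $F\in\cO(U)$. This gives condition (2).

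Let $N=N^0(\Lambda)$, and let $V_T$ be the span of the $e_i(T)$ with $\lambda_i<\Lambda$. For large $T$, the second term of $H^0_T$ is negligible on $V_T$, so $H^0_T\leq Cm^nQ_m$ on $V_T$ with $m=e^T$. We integrate Proposition \ref{det} from $m_0$ to $e^T$, with $V=V_T$ and $R=\Lambda+n$. Computing determinants relative to $H_*$, we get
$$-T\sum_{\lambda_i<\Lambda}\lambda_i(T)\leq NnT-T\Big(N(\Lambda+n)-(\Theta+\epsilon)\frac{(\Lambda+n+R_0)^{n+1}}{(n+1)!}\Big)+O(1).$$
Dividing by $T$ and letting $T\to\infty$ gives
$$\int_0^\Lambda N^0(\sigma)\,d\sigma=\sum_i(\Lambda-\lambda_i)\leq(\Theta+\epsilon)\frac{(\Lambda+n+R_0)^{n+1}}{(n+1)!}.$$
Since $R_0$ does not depend on $\Lambda$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
Integrating Proposition \ref{count} over $\sigma$ and comparing with Lemma \ref{balls}, we obtain $\hat\Theta\leq\Theta+2(n+1)!\,\epsilon$ for every $\epsilon>0$. The opposite inequality is Proposition \ref{upper}.
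\end{proof}

\section{Proof of Theorem \ref{main2}}

In this section, we compare geodesic balls with the tubes around an almost minimizing divisor. Fix a divisor $E$ over $x$, and write
$$w=w_E,\qquad \delta_E=\vol(w)-\Theta\geq0 .$$
We keep the notation of the previous section and assume $\kappa\,w(\fm)\geq1$. Choose an $H_*$-orthonormal basis $g_i$ of $P$ such that each subspace $\{w\geq\sigma\}$ is spanned by some of the $g_i$. We define
$$H^1_T\Big(\sum_ic_ig_i\Big)=\sum_ie^{-\min\{w(g_i),\Lambda\}T}|c_i|^2 .$$
For positive definite forms $H,H'$, let $\dist(H,H')^2$ be the sum of the squared logarithms of the eigenvalues of $H'$ relative to $H$.

\begin{prop}\label{close}
Let $\epsilon>0$. If $\Lambda$ is sufficiently large, then every sequence $T\to\infty$ has a subsequence along which
$$\limsup T^{-2}\dist(H^0_T,H^1_T)^2\leq(\delta_E+\epsilon)\Lambda^{n+2}.$$
\end{prop}

\begin{proof}
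By Lemma \ref{tube}, on the tube $S=S_{nT/A_\omega(E)}$ we have
\begin{equation}\label{tubeT}
|f|^2\leq C_fe^{-w(f)T}\quad(f\in P),\qquad\qquad \int_S|F|^2d\mu\geq ce^{-nT}|F(x)|^2 .
\end{equation}
Thus $\Phi_{H^1_T,T}$ is uniformly bounded on $S$, and $H^1_T$ is admissible. For large $\Lambda$, its counting function satisfies
\begin{equation}\label{N1}
N^1(\sigma)\leq\dim\cO_x/\fa_\sigma(w)\leq(\Theta+\delta_E)\frac{\sigma^n}{n!}+\epsilon\Lambda^n,\qquad\sigma\leq\Lambda .
\end{equation}

Let $f_i$ be an $H^0_T$-orthonormal basis that is orthogonal for $H^1_T$, with $H^1_T(f_i)=e^{-a_i}$. The geodesic $H^t_T$ between these forms is diagonal in this basis, with $H^t_T(f_i)=e^{-ta_i}$. Lemma \ref{convex} applies to the weights
$$\Phi_{H^t_T,T}=\log\Big(1+\sum_ie^{ta_i}|f_i|^2+e^{\Lambda T}|z|^{2M}\Big),$$
so the midpoints $H^{1/2}_T$ satisfy condition (2) of Definition \ref{adm}. They satisfy condition (1) by the monotonicity of the geometric mean. Hence they form an admissible family.

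For an admissible family $H$ with counting function $N$, put
$$D(H)=\lim T^{-2}\dist(H_T,e^{-\Lambda T}H_*)^2=\sum_i(\Lambda-\lambda_i)^2=2\int_0^\Lambda(\Lambda-\sigma)N(\sigma)\,d\sigma .$$
Let $D_0=2\Theta\Lambda^{n+2}/(n+2)!$ be the value corresponding to $N(\sigma)=\Theta\sigma^n/n!$. By Proposition \ref{count}, Theorem \ref{main1} and \eqref{N1},
$$D(H^{1/2})\geq D_0-\epsilon\Lambda^{n+2},\qquad D(H^1)\leq D_0+\Big(\frac{2\delta_E}{(n+2)!}+\epsilon\Big)\Lambda^{n+2}.$$
The function $N^0(\sigma)-\Theta\sigma^n/n!+\epsilon\Lambda^n$ is nonnegative by Proposition \ref{count}, and its integral is at most $2\epsilon\Lambda^{n+1}$ by Lemma \ref{balls}. Therefore $D(H^0)\leq D_0+4\epsilon\Lambda^{n+2}$.

The space of positive definite forms has nonpositive curvature, so the semi-parallelogram law \cite[Chapter 6]{Bh} gives
$$\limsup T^{-2}\dist(H^0_T,H^1_T)^2\leq2D(H^0)+2D(H^1)-4D(H^{1/2})\leq(\delta_E+14\epsilon)\Lambda^{n+2}.$$
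This proves the proposition after renaming $\epsilon$.
\end{proof}

Proposition \ref{close} is an estimate on average. We turn it into an estimate for a single function by considering the multiples of its powers.

\begin{lemma}\label{single}
Let $f\in\fm$ be a nonzero germ given by a polynomial in $z$. Suppose that along a sequence $r\to0$, we have $\sup_{B_r}|f|=r^{a+o(1)}$, and $|f|\geq r^{a+o(1)}$ on a subset of $B_r$ of measure at least $r^{2n\beta+o(1)}$, where $a,\beta\in[1,\infty)$. Then
$$\Big(\frac{|a-w(f)|}{\max\{a,w(f)\}}\Big)^{n+2}\leq C\beta^n\delta_E,$$
where $C$ depends only on $n$ and the constant $C_1$ of Lemma \ref{remez}.
\end{lemma}

\begin{proof}
Let $b=w(f)$, $a'=\max\{a,b\}$ and $\xi=|a-b|/a'$. We may assume $\xi>0$. Choose $\kappa>\deg f$ with $\kappa\,w(\fm)\geq1$, and set
$$l=\Big\lfloor\frac\Lambda{a'}\Big\rfloor,\qquad q=\Big\lfloor\frac{\xi\Lambda}{2nC_1\beta}\Big\rfloor,\qquad V=\{f^lp(z'):\deg p\leq q\}\subset P .$$
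Then $\dim V\geq q^n/n!$. Let $r=e^{-T/2}$, and consider $F=f^lp$ with $\|p\|=1$. All the estimates below are uniform in $p$.

Since $la\leq\Lambda$ and $lb\leq\Lambda$, we have
$$H^0_T(F)\leq e^{-(la+o(1))T},\qquad H^1_T(F)\leq Ce^{-lbT}.$$
Lemma \ref{remez}(2), applied to the subset of $B_r$ in the assumption, gives
$$H^0_T(F)\geq e^{-(la+nC_1\beta q+o(1))T}.$$
Applied to the tube in \eqref{tubeT}, the same lemma gives $w(p)\leq nC_1q$. So the projection of $V$ to the span of the $g_i$ with $w(g_i)\leq lb+nC_1q$ is injective, and
$$H^1_T(F)\geq ce^{-(lb+nC_1q)T}.$$

It follows that one of the ratios $H^0_T/H^1_T$ and $H^1_T/H^0_T$ is at least
$$\exp\big((l|a-b|-nC_1\beta q-o(1))T\big)$$
on all of $V\setminus\{0\}$. By the min-max principle and Proposition \ref{close}, for large $\Lambda$,
$$\frac{q^n}{n!}\big(l|a-b|-nC_1\beta q\big)^2\leq(\delta_E+\epsilon)\Lambda^{n+2}.$$
Letting $\Lambda\to\infty$ and then $\epsilon\to0$, we obtain
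$$\frac1{n!}\Big(\frac\xi{2nC_1\beta}\Big)^n\frac{\xi^2}4\leq\delta_E . \qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
The case of units is trivial. Let $f\in\fm$ be nonzero, and suppose first that it is a polynomial. Let $a$ be any limit point of $\log\sup_{B_r}|f|/\log r$ as $r\to0$. Then $a\geq1$ since $f$ is Lipschitz, and $a<\infty$ by Lemma \ref{remez}(1). The Lipschitz bound also shows that $|f|\geq\frac12\sup_{B_r}|f|$ on some ball of radius $c\sup_{B_r}|f|$ inside $B_r$. So Lemma \ref{single} applies with $\beta=a$. By Theorem \ref{main1}, there are divisors $E_j$ with $\delta_{E_j}\to0$, and the lemma gives $w_{E_j}(f)\to a$. Hence the limit point is unique, and $v(f)$ exists.

Now that the limit exists, (R3) gives
$$\frac1{\mu(B_r)}\int_{B_r}|f|^2d\mu\geq c\sup_{B_{r/2}}|f|^2=r^{2v(f)+o(1)},$$
while $|f|^2\leq r^{2v(f)+o(1)}$ on $B_r$. Thus $|f|^2$ exceeds half of its mean on a subset of $B_r$ of measure $r^{2n+o(1)}$. So Lemma \ref{single} applies with $\beta=1$, which proves \eqref{stab} for polynomials.

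For a general nonzero germ $f$, choose a polynomial $f_L$ with $f-f_L\in\fm^L$. Then $|f-f_L|\leq C_Lr^L$ on $B_r$. By Lemma \ref{remez}(1) on a smaller neighborhood, $\sup_{B_r}|f|\geq r^{C}$ for small $r$, with $C$ depending only on $f$. Hence for large $L$ the limit $v(f)$ exists and equals $v(f_L)$. For each $E$ we also have $w_E(f)=w_E(f_L)$ when $L$ is large. This proves (1) and (3).

By (3), $w_{E_j}/v\to1$ uniformly on $\fm\setminus\{0\}$. Therefore $v$ is a valuation, and $\vol(v)=\lim\vol(w_{E_j})=\Theta$. This proves (2).
\end{proof}

\section{Proof of Theorem \ref{main3} and Corollary \ref{cor}}

In this section, we approximate the Ricci current by boundary divisors. For a klt pair $(X,D)$, we write $\hvol(x,X,D)$ for the normalized volume of \cite{Li}. It is the infimum of $A_{X,D}(E)^n\vol(\ord_E)$ over the divisors $E$ over $x$ \cite{Liu}.

\begin{lemma}\label{approx}
If $X$ is projective, then for all large $m$ there is an effective $\mathbb{Q}$-divisor $D_m$ such that $(X,D_m)$ is klt and, for all divisors $E$ over $X$,
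$$|A_{X,D_m}(E)-A_\omega(E)|\leq\frac Cm A_\omega(E).$$
\end{lemma}

\begin{proof}
Let $\pi:Y\to X$ be a projective resolution that is an isomorphism over $X^\circ$ and whose exceptional locus is a divisor. Choose an effective exceptional divisor $Z$, with local equation $J$, such that $(\pi^*\theta_X)^n\geq c|J|^2dV$ in charts. Write $\omega=\omega_0+\ddbar u$ with $\omega_0$ smooth and $u$ bounded. Let $L$ be an ample line bundle on $X$ with a smooth weight $\phi$ satisfying $\ddbar\phi\geq\omega_0$. As in Lemma \ref{structure},
$$\psi=\pi^*(\phi+u)+\log|J|^2-\log(\pi^*\mu/dV)$$
is a plurisubharmonic weight on $L'=\pi^*L+Z-K_Y$. By \eqref{Aform} and compactness, $\ord_E\psi\leq CA_\omega(E)$. Hence $A_Y(E)\leq CA_\omega(E)$ for all $E$.

By \cite{De}, there is an ample divisor $H$ on $Y$ such that $\cO(mL'+H)\otimes\mathcal{J}(m\psi)$ is globally generated for all $m$, and the multiplier ideals satisfy
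$$m\ord_E\psi-A_Y(E)\leq\ord_E\mathcal{J}(m\psi)\leq m\ord_E\psi .$$
Let $G_m$ be the divisor of a general section of this sheaf. Its moving part is smooth on a log resolution of $\mathcal{J}(m\psi)$, so
$$0\leq\ord_EG_m-\ord_E\mathcal{J}(m\psi)\leq A_Y(E).$$
Since $\pi^*L$ is big, there are $a>0$ and an effective divisor $H'\sim a\pi^*L-H$, and $\ord_EH'\leq CA_Y(E)$. Put $\Gamma_m=(G_m+H')/m$. Then
$$K_Y+\Gamma_m-Z\sim_{\mathbb{Q}}(1+a/m)\pi^*L .$$
So $D_m=\pi_*\Gamma_m$ is effective, $K_X+D_m$ is $\mathbb{Q}$-Cartier, and its pullback is $K_Y+\Gamma_m-Z$. Therefore
$$A_{X,D_m}(E)=A_Y(E)+\ord_EZ-\ord_E\Gamma_m=A_\omega(E)+O(A_Y(E)/m).$$
This is the required estimate, and it shows that $(X,D_m)$ is klt for large $m$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main3}]
By Theorem \ref{main1} and Lemma \ref{approx}, the functions $\Theta_m=n^{-n}\hvol(\cdot,X,D_m)$ converge to $\Theta$ uniformly on $X$. Each $\Theta_m$ is lower semicontinuous in the Zariski topology by the theorem of Blum and Liu \cite{BL}. With $\epsilon_m=\sup_X|\Theta_m-\Theta|$, we have
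$$\{\Theta\leq t\}=\bigcap_m\{\Theta_m\leq t+\epsilon_m\},$$
which is Zariski closed.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
(1) Here $A_\omega=A_{X,D}$, so the first statement is Theorem \ref{main1}. The minimizer of the normalized volume is quasi-monomial \cite{Xu} and unique up to scaling \cite{XZ1}, and its graded ring is finitely generated \cite{XZ2}. Approximating its weights by rational numbers gives a minimizing sequence of divisors converging to it. By Theorem \ref{main2}(3), it is proportional to $v$.

(2) The exceptional divisor of the blow-up of $x$ has $A_\omega=n-\ell$ and volume $1$, which gives the upper bound. Every divisor $E$ over $x$ satisfies $A_\omega(E)\geq(1-1/c)A_X(E)$, and $A_X(E)^n\vol(\ord_E)\geq n^n$ by \cite{dFEM}. This gives the lower bound.

(3) By \cite{NV}, the infimum in question is $S_0(\min_X\Theta)^{-1/n}$. We conclude by Theorem \ref{main1}.
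\end{proof}

\begin{thebibliography}{99}

\bibitem{AH} Ambrosio, L. and Honda, S. {\em New stability results for sequences of metric measure spaces with uniform Ricci bounds from below}, in Measure theory in non-smooth spaces, De Gruyter, 2017

\bibitem{Be1} Berman, R. {\em Bergman kernels and local holomorphic Morse inequalities}, Math. Z. 248 (2004)

\bibitem{Be2} Berman, R. {\em K-polystability of $\mathbb{Q}$-Fano varieties admitting K\"ahler-Einstein metrics}, Invent. Math. 203 (2016)

\bibitem{BBJ} Berman, R., Boucksom, S. and Jonsson, M. {\em A variational approach to the Yau-Tian-Donaldson conjecture}, J. Amer. Math. Soc. 34 (2021)

\bibitem{Bn} Berndtsson, B. {\em Subharmonicity properties of the Bergman kernel and some other functions associated to pseudoconvex domains}, Ann. Inst. Fourier 56 (2006)

\bibitem{BnL} Berndtsson, B. and Lempert, L. {\em A proof of the Ohsawa-Takegoshi theorem with sharp estimates}, J. Math. Soc. Japan 68 (2016)

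\bibitem{Bh} Bhatia, R. {\em Positive definite matrices}, Princeton University Press, 2007

\bibitem{BL} Blum, H. and Liu, Y. {\em The normalized volume of a singularity is lower semicontinuous}, J. Eur. Math. Soc. 23 (2021)

\bibitem{BLQ} Blum, H., Liu, Y. and Qi, L. {\em Convexity of multiplicities of filtrations on local rings}, Compos. Math. 160 (2024)

\bibitem{BFJ} Boucksom, S., Favre, C. and Jonsson, M. {\em Valuations and plurisubharmonic singularities}, Publ. Res. Inst. Math. Sci. 44 (2008)

\bibitem{BG} Brudnyi, Yu. and Ganzburg, M. {\em On an extremal problem for polynomials in $n$ variables}, Math. USSR Izv. 7 (1973)

\bibitem{Ca} Carlen, E. {\em Some integral identities and inequalities for entire functions and their application to the coherent state transform}, J. Funct. Anal. 97 (1991)

\bibitem{CM} Colding, T.H. and Minicozzi, W.P. {\em Weyl type bounds for harmonic functions}, Invent. Math. 131 (1998)

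\bibitem{Cu} Cutkosky, S.D. {\em Asymptotic multiplicities of graded families of ideals and linear series}, Adv. Math. 264 (2014)

\bibitem{DDL} Darvas, T., Di Nezza, E. and Lu, C.H. {\em Monotonicity of nonpluripolar products and complex Monge-Amp\`ere equations with prescribed singularity}, Anal. PDE 11 (2018)

\bibitem{dBS} de Borbon, M. and Spotti, C. {\em Local models for conical K\"ahler-Einstein metrics}, Proc. Amer. Math. Soc. 147 (2019)

\bibitem{dFEM} de Fernex, T., Ein, L. and Musta\c{t}\u{a}, M. {\em Multiplicities and log canonical threshold}, J. Algebraic Geom. 13 (2004)

\bibitem{De} Demailly, J.-P. {\em Analytic methods in algebraic geometry}, International Press, 2012

\bibitem{DK} Demailly, J.-P. and Koll\'ar, J. {\em Semi-continuity of complex singularity exponents and K\"ahler-Einstein metrics on Fano orbifolds}, Ann. Sci. \'Ec. Norm. Sup\'er. 34 (2001)

\bibitem{DG} De Philippis, G. and Gigli, N. {\em Non-collapsed spaces with Ricci curvature bounded from below}, J. \'Ec. polytech. Math. 5 (2018)

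\bibitem{DSz} Dervan, R. and Sz\'ekelyhidi, G. {\em The K\"ahler-Ricci flow and optimal degenerations}, J. Differential Geom. 116 (2020)

\bibitem{DS} Donaldson, S.K. and Sun, S. {\em Gromov-Hausdorff limits of K\"ahler manifolds and algebraic geometry, II}, J. Differential Geom. 107 (2017)

\bibitem{FGS} Fu, X., Guo, B. and Song, J. {\em RCD structures on singular K\"ahler spaces of complex dimension three}, arXiv:2503.08865

\bibitem{Gi} Gigli, N. {\em On the differential structure of metric measure spaces and applications}, Mem. Amer. Math. Soc. 236 (2015)

\bibitem{GZ1} Guan, Q. and Zhou, X. {\em A solution of an $L^2$ extension problem with an optimal estimate and applications}, Ann. of Math. 181 (2015)

\bibitem{GZ2} Guan, Q. and Zhou, X. {\em A proof of Demailly's strong openness conjecture}, Ann. of Math. 182 (2015)

\bibitem{GPSS} Guo, B., Phong, D.H., Song, J. and Sturm, J. {\em Sobolev inequalities on K\"ahler spaces}, arXiv:2311.00221

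\bibitem{GS} Guo, B. and Song, J. {\em Nash entropy, Calabi energy and geometric regularization of singular K\"ahler metrics}, arXiv preprint, 2025

\bibitem{GSS} Guo, B., Song, J. and Sturm, J. {\em Ricci entropy, RCD structures and K\"ahler spaces}, arXiv:2609.28986

\bibitem{HS} Hein, H.-J. and Sun, S. {\em Calabi-Yau manifolds with isolated conical singularities}, Publ. Math. Inst. Hautes \'Etudes Sci. 126 (2017)

\bibitem{Ji} Jiang, R. {\em Cheeger-harmonic functions in metric measure spaces revisited}, J. Funct. Anal. 266 (2014)

\bibitem{Ka} Karmakar, A. {\em Donaldson-Sun theory in the conic case}, arXiv:2608.18432

\bibitem{Li} Li, C. {\em Minimizing normalized volumes of valuations}, Math. Z. 289 (2018)

\bibitem{LX} Li, C. and Xu, C. {\em Stability of valuations: higher rational rank}, Peking Math. J. 1 (2018)

\bibitem{LS1} Liu, G. and Sz\'ekelyhidi, G. {\em Gromov-Hausdorff limits of K\"ahler manifolds with Ricci curvature bounded below}, Geom. Funct. Anal. 32 (2022)

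\bibitem{LS2} Liu, G. and Sz\'ekelyhidi, G. {\em Gromov-Hausdorff limits of K\"ahler manifolds with Ricci curvature bounded below II}, Comm. Pure Appl. Math. 74 (2021)

\bibitem{Liu} Liu, Y. {\em The volume of singular K\"ahler-Einstein Fano varieties}, Compos. Math. 154 (2018)

\bibitem{NV} Nobili, F. and Violo, I.Y. {\em Rigidity and almost rigidity of Sobolev inequalities on compact spaces with lower Ricci curvature bounds}, Calc. Var. Partial Differential Equations 61 (2022)

\bibitem{RW} Ross, J. and Witt Nystr\"om, D. {\em Analytic test configurations and geodesic rays}, J. Symplectic Geom. 12 (2014)

\bibitem{So} Song, J. {\em Riemannian geometry of K\"ahler-Einstein currents}, arXiv:1404.0445

\bibitem{Sz} Sz\'ekelyhidi, G. {\em Singular K\"ahler-Einstein metrics and RCD spaces}, arXiv:2408.10747

\bibitem{WN} Witt Nystr\"om, D. {\em Monotonicity of non-pluripolar Monge-Amp\`ere masses}, Indiana Univ. Math. J. 68 (2019)

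\bibitem{Xu} Xu, C. {\em A minimizing valuation is quasi-monomial}, Ann. of Math. 191 (2020)

\bibitem{XZ1} Xu, C. and Zhuang, Z. {\em Uniqueness of the minimizer of the normalized volume function}, Camb. J. Math. 9 (2021)

\bibitem{XZ2} Xu, C. and Zhuang, Z. {\em Stable degenerations of singularities}, J. Amer. Math. Soc. 38 (2025)

\bibitem{Zh} Zhang, J. {\em On polynomial convergence to tangent cones for singular K\"ahler-Einstein metrics}, arXiv:2407.07382

\end{thebibliography}

\end{document}
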